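\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\HD}{\mathrm{HD}}
\newcommand{\HDh}{\mathrm{HD}_{\mathrm{hyp}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On Ruelle's property for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Ruelle's theorem on the analyticity of Hausdorff dimension does not extend from hyperbolic to stable families of rational maps. First, in every degree $d\geq2$ we construct stable holomorphic families along which the dimension of the Julia set is nowhere real-analytic, or non-differentiable on a dense set, or constant on an open set without being constant. For $d\geq3$ the maps can be polynomials with connected Julia set. More generally, we realize every uniformly convex Lipschitz function, up to an affine change of its values, as a dimension function. Finally, we observe that for the hyperbolic dimension nothing less regular than a convex function can occur.
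\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a rational map of degree $d\geq 2$ and $J(f)$ its Julia set. A compact forward invariant set on which some iterate of $f$ is uniformly expanding is called a hyperbolic set. The hyperbolic dimension $\HDh(f)$ is the supremum of the Hausdorff dimensions of these sets, so that $\HDh(f)\leq \HD(J(f))$. The map $f$ is hyperbolic if all its critical points are attracted to attracting cycles. In this paper we call $f$ a \emph{Misiurewicz map} if one simple critical point is eventually mapped to a repelling cycle and all the other critical points are attracted to attracting cycles. The simplest example is $z^2-2$.

A holomorphic family $(g_t)_{t\in\D}$ of rational maps, parametrized by the unit disk, is \emph{stable} if the Julia sets move by a holomorphic motion which conjugates the dynamics \cite{MSS}. Stable families play the role of quasiconformal deformations of Fuchsian groups. Borrowing the term of Bishop \cite{Bi}, we say that a stable family has \emph{Ruelle's property} if $t\mapsto\HD(J(g_t))$ is real-analytic.

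In 1982, Ruelle \cite{Ru} proved this property for hyperbolic families. The dimension may jump at a bifurcation \cite{Sh,DSZ}, but along stable families analyticity has been extended well beyond hyperbolicity: by Urba\'nski \cite{Ur} to semihyperbolic polynomial-like maps, by Akter and Urba\'nski \cite{AU} to a parabolic family, and in 2025 by Bianchi and He \cite{BH} to Misiurewicz families of polynomials. Avila and Lyubich \cite{AL} studied the range of the dimension on hybrid classes of Feigenbaum maps.

The known counterexamples belong to other settings. In 1994, Astala and Zinsmeister \cite{AZ} found an infinitely generated Fuchsian group without Ruelle's property, and Bishop \cite{Bi} gave a general criterion. Huo and Zinsmeister \cite{HZ} showed that the property fails for all convergence groups of the first kind, while it holds for all finitely generated Fuchsian groups (see \cite{HS} for Kleinian groups). Mayer and Zdunik \cite{MZ} disproved it for the hyperbolic dimension of transcendental entire functions. Irregular dimension functions also occur for non-autonomous iteration \cite{MSU} and for holomorphic motions without dynamics \cite{FRY,RY}. To our knowledge it has remained open whether every stable family of rational maps has Ruelle's property. Since rational maps correspond to finitely generated groups in Sullivan's dictionary, one might expect a positive answer.

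We show that the answer is negative in every degree.

\begin{theorem}\label{fail}
Let $d\geq2$. For each of the following statements there is a stable family $(g_t)_{t\in\D}$ of rational maps of degree $d$ such that the function $t\mapsto\HD(J(g_t))=\HDh(g_t)$ satisfies it:

\emph{(i)} it is $C^\infty$ and nowhere real-analytic;

\emph{(ii)} it is non-differentiable at a dense set of points;

\emph{(iii)} it is constant on $\{|t|\leq 1/2\}$ but not on $\D$.

\noindent If $d\geq3$, the maps $g_t$ can be chosen to be polynomials with connected Julia set.
\end{theorem}

\noindent{\bf Remark:} The degrees are the smallest one can expect, since a counterexample among quadratic polynomials would contradict the conjectured density of hyperbolicity. Moreover, quasiconformally stable parameters are open and dense in any holomorphic family \cite{McS}. Restricting (i) to a smaller disk therefore gives a counterexample whose members are quasiconformally conjugate on the whole sphere.
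\medskip

Theorem \ref{fail} follows from a result which prescribes the dimension exactly, near any Misiurewicz map.

\begin{theorem}\label{real}
Let $f$ be a Misiurewicz map of degree $d\geq2$, let $\mathcal U$ be a neighborhood of $f$ among rational maps of degree $d$, and let $\HD(J(f))<s<2$. Let $\varphi$ be a Lipschitz function on $\overline\D$ such that $\varphi(t)-|t|^2$ is convex, and let $\psi$ be either $\varphi$ or $\max(\varphi,0)$. Then for every sufficiently small $\eps>0$ there is a stable family $(g_t)_{t\in\D}$ in $\mathcal U$ such that
$$\HD(J(g_t))=\HDh(g_t)=s+\eps\psi(t),\qquad t\in\D .$$
The continuation of the critical point of $f$ lying in $J(f)$ is attracted to no attracting cycle of $g_t$. If $f$ is a polynomial and $d\geq3$, the $g_t$ can be chosen to be polynomials.
\end{theorem}

Convexity is the right notion here. A function is locally semiconvex if, near each point, it becomes convex after adding a multiple of $|t|^2$. The next statement is an easy consequence of an argument of Ransford \cite{Ra}.

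\begin{theorem}\label{conv}
Along any stable family with non-empty Fatou sets, the function $t\mapsto\HDh(g_t)$ is locally semiconvex.
\end{theorem}

Thus, up to a positive factor and the addition of a quadratic polynomial, the germs of hyperbolic dimension functions of such families are exactly the germs of convex functions.

Our starting point is the mechanism behind the negative results of \cite{HZ}, which goes back to \cite{AZ,Bi}. The dimension of a limit set is the larger of the dimensions of its conical and escaping parts, and a compactly supported deformation changes only the first. A rational map has no ends, but an infinite nest of return maps around a critical point can replace them. The dimension is then decided deep in the nest, where we are able to damp and steer the effect of the deformation.

To state the basic step we need some notation. Call a rational map \emph{normalized} if $0$ is a simple critical point, and $\infty$ and all the other critical points are attracted to attracting cycles. Let $(f_p)$, $p=(\lambda,a)\in\Omega$, be a holomorphic family of normalized maps over an open set $\Omega\subset\C^2$, and let $\Delta$ be a disk. A \emph{Misiurewicz leaf} is a function $\alpha$, holomorphic near $\overline\Delta$ and with graph in $\Omega$, such that near this graph
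\begin{equation}\label{leaf}
\xi(p):=f_p^{\,l}(0)-\beta(p)=(a-\alpha(\lambda))^m\,U(p).
\end{equation}
Here $l,m\geq1$, $\beta(p)$ is a repelling periodic point depending holomorphically on $p$, and $U$ is holomorphic without zeros. We put
$$\delta_\alpha(\lambda)=\HD\big(J(f_{\lambda,\alpha(\lambda)})\big).$$
Periods are not required to be minimal.

Let $P_c(z)=z^2+c$, let $M$ be the Mandelbrot set and let $\Hh=\{\re w>0\}$. Denote by $\Psi:\Hh\to\C\setminus M$ the covering for which $e^w$ is the B\"ottcher coordinate of the critical value of $P_{\Psi(w)}$. Put
$$\cD(w)=\HD\big(J(P_{\Psi(w)})\big),\qquad \chi(w)=\log\big(1+\sqrt{1-4\Psi(w)}\big).$$
Then $e^{\chi(w)}$ is the multiplier of a repelling fixed point of $P_{\Psi(w)}$, so $\chi$ maps $\Hh$ to $\Hh$. Since $\Psi(w)=e^w+O(1)$, the branches can be chosen so that
\begin{equation}\label{chi}
\chi(w)=\frac w2+\log2+\frac{i\pi}2+\frac{e^{-w/2}}{2i}+O(e^{-\re w}),\qquad \re w\to\infty .
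\end{equation}

\begin{theorem}\label{glue}
Let $\alpha$ be a Misiurewicz leaf, and let $e^{w_0(\lambda)}$ be the multiplier of a repelling periodic point followed holomorphically along $\alpha$. Let $w_*=\sigma w_0+i\tau$ with $\sigma>0$ and $\tau\in\R$. Then there are Misiurewicz leaves $\alpha_k$, carrying repelling periodic points with multipliers $e^{w_k(\lambda)}$, such that uniformly on $\overline\Delta$
$$\alpha_k\to\alpha,\qquad \delta_{\alpha_k}\to\max(\delta_\alpha,\ \cD\circ w_*),\qquad w_k\to\chi\circ w_* .$$
\end{theorem}

The rescaling used in the proof is the classical one which produces small Mandelbrot sets \cite{DH,Mc4}, and our parameters lie in their decorations, for which see \cite{KK}. Bounding dimension by excluding atoms of a limiting conformal measure is the method of \cite{DSZ,Mc3,RL}. The passage to an infinite nest is modeled on Shishikura's category argument \cite{Sh}.

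\section{Proof of Theorem \ref{glue}}

We write $D(x,r)$ for the open disk of center $x$ and radius $r$, and $\A_r=\{r/2\leq|z|<r\}$. The letter $C$ denotes constants which may change from line to line.

A finite measure $\nu$ on $\C$ will be called $\delta$-conformal for a holomorphic map $F$ if $\nu(F(B))=\int_B|F'|^\delta d\nu$ for every Borel set $B$ which contains no critical point and on which $F$ is injective. This property passes to the limit when the measures have bounded mass and converge vaguely, the maps converge locally uniformly and the exponents converge. (Test it on continuous functions supported in a disk of univalence.) It implies that
\begin{equation}\label{conf}
\int_B|(F^n)'|^\delta\,d\nu\leq N\,\nu(F^n(B))\quad\text{if $F^n$ is at most $N$-to-one on $B$.}
\end{equation}

We use two known results. The first is a special case of \cite[Theorems 1.1 and 1.2]{Mc3}.

\begin{lemma}\label{gf}
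Let $F$ be a hyperbolic or Misiurewicz map with $J(F)\subset\C$. Then $\HD(J(F))=\HDh(F)>0$, and there is a non-atomic conformal probability measure of this exponent with support $J(F)$.
\end{lemma}

The second is the stability of hyperbolic sets, see \cite{Sh,PU}.

\begin{lemma}\label{hyp}
Let $X$ be a hyperbolic set of a holomorphic map $F$, and let $F_k\to F$ uniformly near $X$. Then, for large $k$, $F_k$ has a hyperbolic set $X_k$ close to $X$, and $\HD(X_k)\to\HD(X)$. In particular $\HDh$ is lower semicontinuous.
\end{lemma}

Two further remarks will be needed.

(R1) The Fatou set of a Misiurewicz map $f$ is a union of attracting basins. Hence any neighborhood of $J(f)$ contains $J(g)$ for all $g$ close to $f$.

(R2) Suppose that in a holomorphic family of normalized maps the point $0$ is never attracted to an attracting cycle. Every attracting cycle then attracts one of the other critical points, so the number of attracting cycles is locally constant. By \cite[Theorem 4.2]{Mc2} the family is stable.

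\begin{lemma}\label{atom}
Let $F$ be a normalized Misiurewicz map, or let $F=P_c$ with $c\notin M$. Let $\nu\neq0$ be a finite $\delta$-conformal measure with $\delta>\HD(J(F))$. In the first case assume that $\nu$ is carried by $J(F)$. Then $\nu(\{0\})>0$.
\end{lemma}

\begin{proof}
By \eqref{conf} it is enough to show that $\nu$ is carried by the points whose orbit contains $0$. Let $x$ be a point whose orbit avoids $0$.

If $F=P_c$ and $x\notin J(F)$, then $|(F^n)'|$ grows doubly exponentially on a neighborhood $B$ of $x$. So \eqref{conf} with $N=2^n$ gives $\nu(B)=0$.

If $x\in J(F)$, its orbit either lands on a repelling cycle or is infinitely often at a definite distance from the postcritical set. In both cases there are $r>0$ and infinitely many $n$ such that $F^n$ maps a neighborhood of $x$ univalently onto $D(F^n(x),r)$. These neighborhoods shrink to $x$. Let $\mu$ be the measure of Lemma \ref{gf} and $\delta_0<\delta$ its exponent. Koebe's theorem gives radii $r_j\to0$ with
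$$\nu(D(x,r_j))\leq C_x\,r_j^{\delta},\qquad \mu(D(x,r_j))\geq r_j^{\delta_0}/C_x .$$
Thus the lower derivative of $\nu$ with respect to $\mu$ vanishes at $x$. By the Besicovitch differentiation theorem, such points form a $\nu$-null set.
\end{proof}

The following consequence of \eqref{conf} will be applied twice. Let $\nu$ be $\delta$-conformal for $H$, with $\delta\leq2$, and suppose that $\nu(D(x,r'))\leq C(r')^\delta$ for all $r'>0$. If $H$ is at most two-to-one on $D(0,r)$ and $\Lambda>0$, then
\begin{equation}\label{ann}
\left.\begin{array}{l}
|H'|\geq\Lambda r/C\ \text{ on }\A_r\\[2pt]
H(D(0,r))\subset D(x,C\Lambda r^2)
\end{array}\right\}\ \Longrightarrow\ \nu(\A_r)\leq C'r^\delta ,
\end{equation}
where $C'$ depends only on $C$.

\begin{lemma}\label{conc}
Let $g_k\to f$ be normalized Misiurewicz maps, $\delta_k=\HD(J(g_k))$, and let $\mu_k$ be the measures of Lemma \ref{gf}.

\emph{(i)} Let $x\in J(f)$ be a preperiodic point whose orbit avoids $0$, and let $x_k\to x$ be its continuation. Then $\mu_k(D(x_k,r))\leq Cr^{\delta_k}$ for all $r>0$ and all large $k$.

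\emph{(ii)} Let $\beta=f^l(0)$ be periodic, let $\beta_k$ be its continuation, and put $\xi_k=g_k^l(0)-\beta_k$. If $\delta_k\to\delta>\HD(J(f))$, then for every $\eta>0$
$$\liminf_{k\to\infty}\ \mu_k\{|z|\leq\eta|\xi_k|^{1/2}\}>0 .$$

\emph{(iii)} If $\xi_k=0$ for all $k$, then $\delta_k\to\HD(J(f))$.
\end{lemma}

\begin{proof}
(i) Linearize at the repelling cycle on which $x_k$ lands. For each small $r$ this gives an iterate of $g_k$ which is univalent on $D(x_k,r)$ with derivative at least $1/(Cr)$. Now use \eqref{conf}.

(ii) The map $g_k^l$ has a uniformly non-degenerate critical point at $0$. For some $r_0>0$ and all $r$ with $\eta|\xi_k|^{1/2}<r\leq r_0$, we may apply \eqref{ann} with $H=g_k^l$, $x=\beta_k$ and $\Lambda=1$, thanks to (i). Summing over dyadic annuli, we get
$$\mu_k\{\eta|\xi_k|^{1/2}<|z|<r\}\leq C_\eta\, r^{\delta_k},\qquad r\leq r_0 .$$
By (R1) and Lemma \ref{atom}, every weak limit of the $\mu_k$ has an atom at $0$. Taking $r$ small proves (ii).

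(iii) The lower bound comes from Lemmas \ref{gf} and \ref{hyp}. The upper bound follows from (ii), since $\mu_k(\{0\})=0$.
\end{proof}

In particular $\delta_\alpha$ is continuous for every Misiurewicz leaf $\alpha$.

We turn to the theorem. In Steps 1--3 we assume that the given periodic point is the point $\beta$ of \eqref{leaf}. We denote its period by $q$ and its multiplier by $\rho(p)$. We also fix any repelling periodic point $\beta^*(p)$, defined near the graph of $\alpha$, which along $\alpha$ is not in the orbit of $0$. On the new leaves the orbit of $0$ will land on $\beta^*$. We work over a closed disk slightly larger than $\overline\Delta$, and all estimates are uniform in $\lambda$.

\medskip
\noindent{\bf Step 1: the return map.}
By (R2) the Julia sets move holomorphically along $\alpha$. The motion is jointly continuous. It fixes $0$, which is the only point near which the map is not injective on the Julia set. Also, the iterated preimages of any point of the Julia set are dense in it. So we can follow along the whole graph, and then holomorphically in a neighborhood of it, two kinds of points:
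\begin{itemize}
\item a point $x_0(p)$, as close to $\beta(p)$ as we wish, such that $f_p^N(x_0)=0$ and $(f_p^N)'(x_0)\neq0$ for some $N$;
\item a point $x(p)\neq0$, as close to $0$ as we wish, whose orbit contains no critical point and lands on $\beta^*(p)$.
\end{itemize}
The point $x$ will be chosen in Step 2.

Let $L_p$ be the linearizing map at $\beta(p)$. It is univalent on a fixed disk $D(0,r_1)$ and satisfies $L_p(0)=\beta(p)$ and $f_p^q(L_p(v))=L_p(\rho v)$ for $|\rho v|<r_1$. Choose $x_0=L_p(u)$ with $0<|u(p)|<r_1/2$, and write
\begin{align*}
\Theta_p(v)&=f_p^N(L_p(u+v))=Bv+O(v^2),\\
h_p(z)&=L_p^{-1}(f_p^{\,l}(z))=h_p(0)+Az^2+O(z^3).
\end{align*}
The coefficients $A(p)$ and $B(p)$ do not vanish. Whenever $v=\rho^nh_p(z)-u$ is small, we have
\begin{equation}\label{ret}
f_p^{\,N+nq+l}(z)=\Theta_p(v).
\end{equation}
Put
$$\kappa=AB\rho^n,\qquad c=B\kappa\,(\rho^nh_p(0)-u).$$
The second relation says that $h_p(0)=\rho^{-n}\big(u+c/(AB^2\rho^n)\big)$. By \eqref{leaf}, $h_p(0)=\big((a-\alpha(\lambda))V(p)\big)^m$ with $V$ holomorphic and non-vanishing on a simply connected neighborhood of the graph. So the relation holds if
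$$a-\alpha(\lambda)=V^{-1}\rho^{-n/m}\big(u+c/(AB^2\rho^n)\big)^{1/m},$$
for fixed branches of the roots.

Let $c$ range over a fixed bounded disk. The right-hand side is exponentially small in $n$ on a fixed neighborhood of the graph. By Rouch\'e's theorem, for large $n$ there is a unique solution $a=a_n(\lambda,c)$ in this neighborhood. It is holomorphic and exponentially close to $\alpha(\lambda)$. Since $c$ is a holomorphic function of $p$, the pair $(\lambda,c)$ is a local coordinate system. At $p=(\lambda,a_n(\lambda,c))$ we have
\begin{equation}\label{kap}
|\xi(p)|\leq C/|\kappa|,\qquad \log\kappa=n\,w_0(\lambda)+O(1),
\end{equation}
for a holomorphic branch of the logarithm.

Define $G(\zeta)=\kappa f_p^{\,N+nq+l}(\zeta/\kappa)$. For $z=\zeta/\kappa$, the variable $v$ in \eqref{ret} satisfies $B\kappa v=c+\zeta^2(1+O(z))$. Therefore
$$G(\zeta)=B\kappa v\,(1+O(v)),\qquad G'(\zeta)=2\zeta\,(1+O(v)+O(z)).$$
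Fix a small $\eps_0>0$ and put $W=D(0,\eps_0|\kappa|^{1/2})$. For large $n$ the map $G$ is at most two-to-one on $W$, because $h_p$ is at most two-to-one and $\Theta_p$ is univalent near $0$. On $W$ it satisfies
\begin{equation}\label{G1}
|G(\zeta)-P_c(\zeta)|\leq C\,\frac{1+|\zeta|^4}{|\kappa|},\qquad |G'(\zeta)-2\zeta|\leq\frac{|\zeta|}{10}.
\end{equation}
In particular $G-P_c\to0$ locally uniformly as $n\to\infty$. If $\eps_0$ is small enough, there is also $R_0\geq4$ such that
\begin{equation}\label{G2}
|G(\zeta)/\zeta^2-1|\leq 1/10\qquad(\zeta\in W,\ |\zeta|\geq R_0).
\end{equation}

\medskip
\noindent{\bf Step 2: the new leaves.}
Let $\theta=\frac14\min\re w_*>0$. We take
$$c=\Psi(w),\qquad (\lambda,w)\in\mathcal V=\{|w-w_*(\lambda)|\leq\theta\},\qquad n=\lfloor2^k\sigma\rfloor,$$
and let $k\to\infty$. The values of $c$ stay in a compact subset of $\C\setminus M$, and this fixes $\eps_0$ and $R_0$. We now choose $x(p)$ with $|x|<\eps_0^2/10$.

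By \eqref{G2} and Rouch\'e's theorem, the equation $G(y)=\kappa x$ has exactly two solutions in $\frac12W$. They tend to infinity with $k$, and they are simple by \eqref{G1}. Since $\mathcal V$ is simply connected, we can follow one of them, $y(\lambda,w)$, holomorphically. By \eqref{G2} and \eqref{kap}, it has a holomorphic logarithm equal to $2^{k-1}\sigma w_0+O(1)$. Adding a suitable multiple of $2\pi i$, we get
\begin{equation}\label{logy}
\log y=2^{k-1}w_*(\lambda)+O(1),\qquad \log|\kappa|^{1/2}=2^{k-1}\re w_*(\lambda)+O(1).
\end{equation}

Let $\zeta_j=G^j(0)$, and fix a large $j_0$ such that $|P_c^{j_0}(0)|>2R_0$ on $\mathcal V$. By the definition of the B\"ottcher coordinate, for a suitable branch of the first logarithm,
\begin{equation}\label{bott}
w=2^{1-j_0}\log P_c^{j_0}(0)+\sum_{j\geq j_0}2^{-j}\Log\frac{P_c^{j+1}(0)}{P_c^j(0)^2},
\end{equation}
where $\Log$ is the principal branch. Choose $\log\zeta_{j_0}$ close to $\log P_c^{j_0}(0)$. As long as $\zeta_j\in W$, put
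$$\log\zeta_{j+1}=2\log\zeta_j+\Log(\zeta_{j+1}/\zeta_j^2).$$
By \eqref{G2} the last term has modulus less than $1$. If $j_0$ and then $k$ are large, it follows that $|2^{1-j}\log\zeta_j-w|\leq\theta$ whenever $\log\zeta_j$ is defined. For $j\leq k-1$ this gives
$$\log|\zeta_j|\leq2^{k-2}(\re w_*+2\theta)\leq\tfrac34\,2^{k-1}\re w_* ,$$
so $\zeta_j\in\frac12W$ by \eqref{logy}. By induction, $\log\zeta_k$ is defined on all of $\mathcal V$.

For each fixed $j$ we have $\zeta_j\to P_c^j(0)$. Comparing with \eqref{bott} term by term, we find that $2^{1-k}\log\zeta_k\to w$ uniformly. Hence
$$2^{1-k}(\log\zeta_k-\log y)\to w-w_*(\lambda)\quad\text{uniformly on }\mathcal V .$$
For large $k$ the left-hand side has a unique zero $w=\omega_k(\lambda)$. This zero is simple and holomorphic in $\lambda$, and $\omega_k\to w_*$. Define
$$\alpha_k(\lambda)=a_n\big(\lambda,\Psi(\omega_k(\lambda))\big).$$

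Clearly $\alpha_k\to\alpha$. On the graph of $\alpha_k$ we have $\zeta_k=y$ and $\zeta_{k+1}=\kappa x$, so $f_p^{\,l'}(0)=\beta^*(p)$ for some $l'$. Since $G'(y)\neq0$ and the orbit of $x$ is not critical, $f_p^{\,l'}(0)-\beta^*(p)$ is a non-vanishing multiple of $\zeta_k-y$ near this graph. Thus $\alpha_k$ is a Misiurewicz leaf, with $m=1$.

Along $\alpha_k$ the maps $G$ converge to $P_{\Psi(w_*(\lambda))}$. So they have repelling fixed points with multipliers $e^{w_k}$, where $w_k\to\chi\circ w_*$. After division by $\kappa$, these are repelling periodic points of $f_p$.

\medskip
\noindent{\bf Step 3: the dimension.}
Let $\lambda_k\to\lambda$ in $\overline\Delta$, possibly along a subsequence of indices $k$. Put
$$g_k=f_{\lambda_k,\alpha_k(\lambda_k)},\quad f=f_{\lambda,\alpha(\lambda)},\quad c_\infty=\Psi(w_*(\lambda)),\quad \delta_k=\HD(J(g_k)).$$
From now on $G$, $W$, $\kappa$, $x$ and $\zeta_j$ refer to $g_k$. It suffices to prove that $\delta_k$ tends to
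$$\delta_{\max}=\max\big(\HD(J(f)),\ \HD(J(P_{c_\infty}))\big).$$
Hyperbolic sets of $G$ lie in $\kappa J(g_k)$. So Lemma \ref{hyp}, applied to $g_k\to f$ and to $G\to P_{c_\infty}$, gives $\liminf\delta_k\geq\delta_{\max}$.

Suppose that $\delta_k\to\delta>\delta_{\max}$ along a subsequence. Let $\nu_k$ be the image of the measure $\mu_k$ of Lemma \ref{conc} under $z\mapsto\kappa z$. It is a non-atomic probability measure, $\delta_k$-conformal for $G$. By Lemma \ref{conc}(ii) and \eqref{kap}, we have $\liminf\nu_k(W)>0$. Since $|G'(\zeta)|\geq|\zeta|$ on $W$, inequality \eqref{conf} gives
$$\nu_k(W\setminus D(0,R))\leq2R^{-\delta_k}\qquad(R>0).$$
Hence a subsequence of $(\nu_k)$ converges vaguely to a non-zero finite measure $\nu$, which is $\delta$-conformal for $P_{c_\infty}$. By Lemma \ref{atom}, $\nu(\{0\})>0$.

\medskip
\noindent{\bf Claim:} There are $r_0,C>0$ such that $\nu_k(\A_r)\leq Cr^{\delta_k}$ for all $r\leq r_0$ and all large $k$.
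\medskip

Since $\nu_k(\{0\})=0$, the claim gives $\nu_k(D(0,r))\leq Cr^{\delta_k}$. Then $\nu(\{0\})=0$, which is a contradiction. So only the claim remains to be proved.

We begin with very small $r$. For $1\leq j\leq k$ we have
$$\zeta_j\in\tfrac12W,\qquad |\zeta_j|\geq1/C,\qquad |\zeta_{j+1}|\geq|\zeta_j|^2/C.$$
The last two bounds follow from \eqref{G2} for $j\geq j_0$, and from $P_{c_\infty}^j(0)\neq0$ for $j\leq j_0$. On $D(\zeta_j,|\zeta_j|/2)$, \eqref{G1} gives $|G'-2\zeta_j|<2|\zeta_j|$. Hence $G$ is univalent on this disk and
$$G\big(D(\zeta_j,\eta|\zeta_j|)\big)\subset D(\zeta_{j+1},C\eta|\zeta_{j+1}|)\qquad(\eta\leq1/2).$$
So there is $K\geq4$, independent of $k$, such that $G^k$ is univalent on $D(\zeta_1,K^{-k})$. It sends $\zeta_1$ to $\kappa x$. Let $\Lambda=|(G^k)'(\zeta_1)|$.

If $r\leq K^{-k}$, then $G(D(0,r))\subset D(\zeta_1,2r^2)\subset D(\zeta_1,K^{-k}/2)$. By Koebe's theorem, $H=G^{k+1}$ is at most two-to-one on $D(0,r)$, satisfies $|H'|\geq\Lambda r/C$ on $\A_r$, and maps $D(0,r)$ into $D(\kappa x,C\Lambda r^2)$. By Lemma \ref{conc}(i) and $|\kappa|\geq1$,
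$$\nu_k(D(\kappa x,r'))=\mu_k(D(x,r'/|\kappa|))\leq C(r')^{\delta_k}\qquad(r'>0).$$
The claim for these $r$ now follows from \eqref{ann}.

It remains to treat $K^{-k}<r\leq r_0$. Since $G\to P_{c_\infty}$, we can choose $r_0$ so that on $D(0,r_0)$
$$R_0\leq|G^{j_0}|\leq C,\qquad |(G^{j_0})'(\zeta)|\geq|\zeta|/C .$$
By \eqref{G2} and induction, $2^{2^i}\leq|G^{j_0+i}|\leq C^{2^i}$ on this disk for $0\leq i\leq k/2$. These iterates do stay in $W$, because $\log|\kappa|$ is comparable to $2^k$. Take $i=\lfloor k/2\rfloor$. The map $G^{j_0+i+1}$ is at most $2^{j_0+i+1}$-to-one on $\A_r$, and its derivative there is at least $2^{2^i}r/C$. By \eqref{conf},
$$\nu_k(\A_r)\leq2^{j_0+i+1}\Big(\frac{C}{2^{2^i}r}\Big)^{\delta_k}\leq2^{j_0+i+1}\big(CK^{2k}2^{-2^i}\big)^{\delta_k}\,r^{\delta_k}.$$
The factor in front of $r^{\delta_k}$ tends to $0$, because $\delta_k\to\delta>0$. This proves the claim.

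\medskip
\noindent{\bf Step 4: an arbitrary periodic point.}
Let $\gamma$ be the periodic point given in the theorem. If it lies on the cycle of $\beta$, we increase $l$ and use $\gamma$ in place of $\beta$.

Otherwise $\gamma$ is not in the orbit of $0$. Note that $\cD(w)\to0$ uniformly as $\re w\to\infty$. We first apply Steps 1--3 to $\beta$, with $\beta^*=\gamma$ and with $\sigma$ so large that the maximum in the conclusion equals $\delta_\alpha$. This gives Misiurewicz leaves $\alpha'_j\to\alpha$ with $\delta_{\alpha_j'}\to\delta_\alpha$, on which the orbit of $0$ lands on $\gamma$. The logarithms of the multipliers of $\gamma$ along $\alpha_j'$ converge to $w_0$. We then apply Steps 1--3 to each $\alpha_j'$, with the given $\sigma$ and $\tau$, and take a diagonal sequence.\qed

\section{Proof of Theorem \ref{real}}

After a conjugacy, which is a translation if $f$ is a polynomial, we may assume that $f$ is normalized. By the polynomial case we mean that $f$ is a polynomial and $d\geq3$.

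We first choose the family. For this we need a theorem of McMullen \cite[Corollary 2.3]{Mc1}: apart from flexible Latt\`es maps, the multipliers of all the cycles determine a rational map of given degree up to finitely many conjugacy classes.

\begin{lemma}\label{fam}
There are a holomorphic family $(f_p)_{p\in\Omega}$ of normalized maps in $\mathcal U$ and a disk $\Delta$ with $\overline\Delta\subset\Hh$ such that:

\emph{(i)} $\alpha_0=0$ is a Misiurewicz leaf, and $\delta_{\alpha_0}<s$ on $\overline\Delta$;

\emph{(ii)} $f_{\lambda,a}$ has a repelling periodic point, holomorphic in $(\lambda,a)$, with multiplier $e^\lambda$;

\emph{(iii)} $\inf_{p\in\Omega}\HD(J(f_p))>0$.

\noindent In the polynomial case the $f_p$ are polynomials.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of rational maps (in the polynomial case, polynomials) $g$ of degree $d$ with $g(0)\neq\infty$ and $g'(0)=0$. It is a connected complex manifold of dimension $2d$ (respectively $d$), and its elements near $f$ are normalized. Near $f$ put $\xi(g)=g^l(0)-\beta(g)$, where $\beta(g)$ continues the periodic point $f^l(0)$. This function does not vanish identically. Otherwise $0$ would be preperiodic for every $g\in\mathcal P$, which is false for $z^d+10$.

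Let $Z=\{\xi=0\}$. By Lemma \ref{conc}(iii), we have $\HD(J(g))<s$ for $g\in Z$ close to $f$. Near a suitable smooth point of $Z$ close to $f$, there is a coordinate $a$ such that $Z=\{a=0\}$ and $\xi$ is a non-vanishing multiple of $a^m$. Let $Y$ be a small ball in $Z$ around that point. The maps in $Y$ have no indifferent cycles, so all periodic points and their multipliers are holomorphic on $Y$.

Suppose that all repelling multipliers are constant on $Y$. Let $Q$ be a common multiple of the attracting periods, and let $y_1,\dots,y_r$ be the multipliers of $g^Q$ at its attracting fixed points. Write $S_n=\sum_iy_i^n$. The holomorphic index formula for $g^{jQ}$ shows that
$$\sum_i\frac1{1-y_i^j}=r+\sum_{n\geq1}S_{jn}$$
is constant on $Y$ for every $j\geq1$. The $S_n$ decay exponentially, so M\"obius inversion shows that each $S_j$ is constant. Hence the attracting multipliers are constant too. Latt\`es maps have no attracting cycles, so by McMullen's theorem $Y$ lies in finitely many conjugacy classes. Each class meets $\mathcal P$ in a set of dimension at most $2$ (respectively $1$). This is impossible, since $\dim Y=2d-1\geq3$ (respectively $d-1\geq2$).

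So, at some point of $Y$, a repelling multiplier has non-zero differential along $Y$. Its logarithm $\lambda$ and the function $a$ are part of a coordinate system of $\mathcal P$ at that point. We freeze the other coordinates and take $\Omega$ and $\Delta$ small. Then (i) and (ii) hold, and (iii) follows from Lemma \ref{hyp}.
\end{proof}

We fix this family. By (iii) there is $R_*>0$ such that $\cD(w)<\HD(J(f_p))$ whenever $\re w>R_*$ and $p\in\Omega$. From now on, convergence of functions is uniform on $\overline\Delta$ unless stated otherwise.

Call a continuous function $w:\overline\Delta\to\Hh$ \emph{admissible} if the following holds for every Misiurewicz leaf $\alpha$. There are Misiurewicz leaves $\alpha_k$ carrying repelling periodic points with multipliers $e^{w_k}$, and numbers $\sigma_k>0$ and $\tau_k\in\R$, such that
$$\alpha_k\to\alpha,\qquad\delta_{\alpha_k}\to\delta_\alpha,\qquad\sigma_kw_k+i\tau_k\to w .$$
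We record three properties.

(A1) The function $w(\lambda)=\lambda$ is admissible. Admissibility is preserved by $w\mapsto\sigma w+i\tau$, for $\sigma>0$ and $\tau\in\R$, and by uniform limits with values in $\Hh$.

(A2) If $w$ is admissible and $\alpha$ is a Misiurewicz leaf, there are Misiurewicz leaves $\alpha_k\to\alpha$ with $\delta_{\alpha_k}\to\max(\delta_\alpha,\cD\circ w)$.

(A3) If $w$ is admissible and $\re w>R_*$ on $\overline\Delta$, then $\chi\circ w$ is admissible.

Property (A1) follows from the definition and Lemma \ref{fam}(ii). For (A2) and (A3), apply Theorem \ref{glue} to the leaves given by the definition and take a diagonal sequence. In (A3) the maximum equals $\delta_\alpha$ by the choice of $R_*$.

The next lemma shows that the dependence on $\lambda$ can be damped at will. In particular, all constants in $\Hh$ are admissible.

\begin{lemma}\label{damp}
Let $\lambda_1\in\overline\Delta$, $z\in\Hh$ and $0\leq\sigma<\re z/\re\lambda_1$. Then $\lambda\mapsto z+\sigma(\lambda-\lambda_1)$ is admissible.
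\end{lemma}

\begin{proof}
Let $b=\min_{\overline\Delta}\re\lambda>0$. For large $R$ and $\re w\geq b$, formula \eqref{chi} gives
$$T_R(w):=\frac2R\Big(\chi(Rw)-\frac{i\pi}2\Big)=w+\frac{2\log2}R+O\big(R^{-1}e^{-Rb/2}\big).$$
So $T_R$ maps $\{\re w\geq b\}$ into itself. By (A1) and (A3), it preserves the admissibility of functions with values in this half-plane. Given $r>0$, apply $T_R$ exactly $\lfloor rR/(2\log2)\rfloor$ times to the function $\lambda$. The result is $\lambda+r+O(1/R)$. Letting $R\to\infty$, we see that $\lambda+r$ is admissible. Hence so is $\sigma(\lambda+r)+i\tau$, which proves the lemma for $\sigma>0$. The case $\sigma=0$ follows by taking a limit.
\end{proof}

The function $\cD$ is real-analytic \cite{Ru} and subharmonic \cite{Ra}, and its infimum is $0$. Its supremum is $2$, by Lemma \ref{hyp} and Shishikura's theorem \cite{Sh} that $\HDh(P_c)=2$ for some $c\in\partial M$. These facts allow us to prescribe the value and the gradient of $\cD\circ w$ at a point.

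\begin{lemma}\label{jet}
There are $\eta,C_0>0$ with the following property. For all $\lambda_1\in\overline\Delta$, $s_1\in(s-\eta,s+\eta)$ and $v\in D(0,\eta)$, there is an admissible $w$ such that on $\overline\Delta$
$$\big|\cD(w(\lambda))-s_1-\re\big(v(\lambda-\lambda_1)\big)\big|\leq C_0|v|^2|\lambda-\lambda_1|^2 .$$
\end{lemma}

\begin{proof}
Take a point of $\Hh$ where $\cD<s$, and the largest hyperbolic disk centered there on which $\cD<s$. Its radius is finite because $s<2$. At some boundary point $z_*$ we have $\cD(z_*)=s$, and Hopf's lemma gives $\nabla\cD(z_*)\neq0$. So each $s_1$ close to $s$ equals $\cD(z_1)$ for some $z_1$ close to $z_*$, and
$$\cD(z_1+h)=s_1+\re(v_1h)+O(|h|^2),\qquad |v_1|\geq1/C .$$
Put $b=v/v_1$. It is enough to find an admissible function of the form
\begin{equation}\label{want}
w(\lambda)=z_1+b(\lambda-\lambda_1)+O(|b|^2|\lambda-\lambda_1|^2),
\end{equation}
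with a uniform constant. If $b=0$ we take the constant function $z_1$, so assume $b\neq0$.

For $z,z'\in\Hh$, let $S_{z,z'}$ be the unique map $w\mapsto\sigma w+i\tau$ sending $z$ to $z'$. By \eqref{chi}, $\chi'$ is not constant. So there is a compact segment $I\subset\{\re z>R_*\}$ on which $\chi'\neq0$ and $\arg\chi'$ is not constant. Fix $N$ such that $N\arg\chi'$ takes every value modulo $2\pi$ on $I$. For $z\in I$ put
$$\Gamma_z=S_{z,z_1}\circ\big(S_{\chi(z),z}\circ\chi\big)^{N},$$
where the power denotes iteration. Then $\Gamma_z(z)=z_1$ and $\arg\Gamma_z'(z)=N\arg\chi'(z)$.

By compactness, $|\Gamma_z'(z)|$ is bounded below. Also by compactness, there is a disk of fixed radius about $z$ on which $\Gamma_z''$ is uniformly bounded, and whose first $N$ images under $S_{\chi(z),z}\circ\chi$ lie, like the disk itself, in $\{\re w>R_*\}$.

Choose $z\in I$ with $\arg\Gamma_z'(z)=\arg b$, and put $\sigma=|b|/|\Gamma_z'(z)|$. If $\eta$ is small, the function
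$$w(\lambda)=\Gamma_z\big(z+\sigma(\lambda-\lambda_1)\big)$$
is admissible by Lemma \ref{damp}, (A1) and (A3). It satisfies \eqref{want}.
\end{proof}

The last lemma passes to the infinite nest. The strict inequalities in its hypothesis leave room for the error made at each level, and this is why the limit can be prescribed exactly.

\begin{lemma}\label{limit}
Let $E>\delta_{\alpha_0}$ be a continuous function on $\overline\Delta$. Suppose that $E$ is the pointwise supremum of those functions $\cD\circ w$, with $w$ admissible, which are strictly less than $E$ on $\overline\Delta$. Then there is a holomorphic function $\alpha_\infty$ on $\Delta$, with graph in $\Omega$, such that the maps $F_\lambda=f_{\lambda,\alpha_\infty(\lambda)}$ form a stable family and
$$\HD(J(F_\lambda))=\HDh(F_\lambda)=E(\lambda),\qquad\lambda\in\Delta .$$
Moreover, $0$ is attracted to no attracting cycle of $F_\lambda$.
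\end{lemma}

\begin{proof}
By compactness, for each $j$ there are finitely many of the functions in question whose maximum exceeds $E-1/j$. Listing all of them, we obtain a sequence $e_n=\cD\circ w_n<E$ with $\limsup e_n(\lambda)=E(\lambda)$ for every $\lambda$.

We construct Misiurewicz leaves $\alpha_n$ and numbers $\eta_n>0$, for $n\geq1$, by induction. By (A2) we can choose $\alpha_n$ so that
\begin{equation}\label{ind}
\max(\delta_{\alpha_{n-1}},e_n)-2^{-n}<\delta_{\alpha_n}<E\quad\text{on }\overline\Delta,
\end{equation}
and, if $n\geq2$, so that $|\alpha_n-\alpha_{n-1}|\leq2^{-n}\min_{j<n}\eta_j$.

We then choose $\eta_n$ so small that, whenever $\lambda\in\overline\Delta$ and $|a-\alpha_n(\lambda)|\leq\eta_n$, we have $(\lambda,a)\in\Omega$ and:
\begin{itemize}
\item[(a)] $\HDh(f_{\lambda,a})>\delta_{\alpha_n}(\lambda)-1/n$;
\item[(b)] $J(f_{\lambda,a})$ is covered by finitely many open disks, of radii $r_i<1$, with
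$$\sum_i r_i^{\,\delta_{\alpha_n}(\lambda)+1/n}<1/n .$$
\end{itemize}
This is possible. On the graph of $\alpha_n$, statement (a) holds by Lemma \ref{gf}, and (b) holds by the definition of Hausdorff dimension and the compactness of the Julia set. Both persist near each point of the graph, by Lemma \ref{hyp}, (R1) and the continuity of $\delta_{\alpha_n}$. Finally, the graph over $\overline\Delta$ is compact.

The $\alpha_n$ converge uniformly to a function $\alpha_\infty$, holomorphic on $\Delta$, with $|\alpha_\infty-\alpha_n|\leq\eta_n$ for all $n$. By \eqref{ind} we have $e_j-2^{1-j}<\delta_{\alpha_n}<E$ for $n\geq j$. Hence $\delta_{\alpha_n}\to E$ pointwise.

Now (a) gives $\HDh(F_\lambda)\geq E(\lambda)$. For every $\delta>E(\lambda)$, statement (b) shows that $J(F_\lambda)$ has zero $\delta$-dimensional Hausdorff measure. This proves the dimension formula.

The condition that $0$ be attracted to an attracting cycle is open, and it fails on every leaf $\alpha_n$. So it fails for $F_\lambda$, and the family is stable by (R2).
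\end{proof}

To finish the proof of the theorem, write $\Delta=D(\lambda_0,r)$ and $\lambda=\lambda_0+rt$, and put $E(\lambda)=s+\eps\psi(t)$. For small $\eps$ we have $E>\delta_{\alpha_0}$.

Let $L$ be a Lipschitz constant of $\varphi$. Since $\varphi-|t|^2$ is convex, for every $t_1\in\overline\D$ there is $v_0\in\C$ with $|v_0|\leq L$ such that
$$\varphi(t)\geq\varphi(t_1)+\re\big(v_0(t-t_1)\big)+|t-t_1|^2,\qquad t\in\overline\D .$$
(For $t_1$ on the boundary, take a limit from the interior.) Let $0<\eps'<\eps$, and apply Lemma \ref{jet} with
$$\lambda_1=\lambda_0+rt_1,\qquad s_1=s+\eps\varphi(t_1)-\eps',\qquad v=\eps v_0/r .$$
This is allowed for all $t_1$ once $\eps$ is small. If also $C_0L^2\eps\leq1$, the resulting admissible function satisfies
$$\cD(w(\lambda))\leq s_1+\eps\re\big(v_0(t-t_1)\big)+C_0\eps^2L^2|t-t_1|^2\leq s+\eps\varphi(t)-\eps' ,$$
and $\cD(w(\lambda_1))=s+\eps\varphi(t_1)-\eps'$.

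Letting $\eps'\to0$, we see that the hypothesis of Lemma \ref{limit} holds when $\psi=\varphi$. When $\psi=\max(\varphi,0)$ we use in addition the constant functions $s-\eps'$, given by Lemma \ref{jet} with $v=0$. In both cases $g_t=F_{\lambda_0+rt}$ is the required family.\qed

\section{Proof of Theorem \ref{fail}}

We need a Misiurewicz map of each degree. For $d=2$ take $f(z)=z^2-2$, regarded as a rational map. For $d\geq3$ consider the polynomials
$$z\mapsto b\,z^{d-1}\big(d-(d-1)z\big),\qquad b\in\C\setminus\{0\}.$$
Their finite critical points are the fixed point $0$ and the simple critical point $1$. The orbit of $1$ tends to $0$ when $|b|$ is small and to $\infty$ when $|b|$ is large. So the iterates of $1$ do not form a normal family of functions of $b$. By Montel's theorem, there is a value of $b$ for which $1$ is eventually mapped to a repelling cycle. Let $f$ be this polynomial.

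In all cases $\HD(J(f))<2$, because $f$ is geometrically finite with non-empty Fatou set \cite{Mc3}. Fix $s$ with $\HD(J(f))<s<2$, and apply Theorem \ref{real} with the following functions.

(i) Take $\psi(t)=|t|^2+\phi(\re t)$, where $\phi''$ is a positive, $C^\infty$, nowhere analytic function on $\R$.

(ii) Take $\psi(t)=|t|^2+\sum_{j\geq1}2^{-j}|t-t_j|$, where $(t_j)$ is dense in $\D$. This convex function has more than one subgradient at each $t_j$.

(iii) Take $\psi(t)=\max(|t|^2-1/4,\,0)$.

For $d\geq3$ we obtain polynomials $g_t$. If $\mathcal U$ is small, their critical points near $0$ are attracted to a finite fixed point. The remaining finite critical point is attracted to no attracting cycle, and in particular not to $\infty$. Hence $J(g_t)$ is connected.\qed

\section{Proof of Theorem \ref{conv}}

We follow Ransford's argument for hyperbolic families \cite{Ra}. The statement is local and the Julia sets move continuously. After a conjugacy and a change of parameter, we may therefore assume that all the $J(g_t)$, $t\in\D$, lie in a fixed compact subset of $\C$. Let $H_t:J(g_0)\to J(g_t)$ be the holomorphic motion.

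Recall from \cite{PU} that $\HDh(g)$ is the supremum of the ratios of entropy to Lyapunov exponent, taken over the ergodic invariant probability measures of positive entropy on $J(g)$. By Ruelle's inequality, each such ratio lies in $(0,2]$. The conjugacy $H_t$ preserves entropy, so
$$\HDh(g_t)=\sup_\mu\frac1{u_\mu(t)},\qquad u_\mu(t)=\frac1{h(\mu)}\int\log\big|g_t'(H_t(x))\big|\,d\mu(x)\geq\frac12,$$
where $\mu$ runs over these measures for $g_0$ and $h(\mu)$ is the entropy.

Such a measure $\mu$ has no atoms. Also, $H_t$ maps non-critical points to non-critical points, since these are the points near which the map is injective on the Julia set. So for $\mu$-almost every $x$ the integrand is harmonic in $t$, and it is bounded above locally uniformly in $t$. By Fubini's theorem and Harnack's inequality, $u_\mu$ is harmonic.

On $\{|t|<1/2\}$, the first and second derivatives of a positive harmonic function $u$ on $\D$ are bounded by $Cu$, with $C$ absolute. Hence the second derivatives of $1/u_\mu$ are bounded there by an absolute constant. So there is $K$, independent of $\mu$, such that $K|t|^2+1/u_\mu(t)$ is convex on this disk. A supremum of convex functions is convex, and the theorem follows.\qed

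\begin{thebibliography}{99}

\bibitem{AU} H. Akter and M. Urba\'nski, Real analyticity of Hausdorff dimension of Julia sets of parabolic polynomials $f_\lambda(z)=z(1-z-\lambda z^2)$, Illinois J. Math. 55 (2011), 157--184.

\bibitem{AZ} K. Astala and M. Zinsmeister, Holomorphic families of quasi-Fuchsian groups, Ergodic Theory Dynam. Systems 14 (1994), 207--212.

\bibitem{AL} A. Avila and M. Lyubich, Hausdorff dimension and conformal measures of Feigenbaum Julia sets, J. Amer. Math. Soc. 21 (2008), 305--363.

\bibitem{BH} F. Bianchi and Y. M. He, Analyticity of the Hausdorff dimension and metric structures on Misiurewicz families of polynomials, arXiv:2508.12493.

\bibitem{Bi} C. J. Bishop, A criterion for the failure of Ruelle's property, Ergodic Theory Dynam. Systems 26 (2006), 1733--1748.

\bibitem{DH} A. Douady and J. H. Hubbard, On the dynamics of polynomial-like mappings, Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 287--343.

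\bibitem{DSZ} A. Douady, P. Sentenac and M. Zinsmeister, Implosion parabolique et dimension de Hausdorff, C. R. Acad. Sci. Paris S\'er. I 325 (1997), 765--772.

\bibitem{FRY} A. Fuhrer, T. Ransford and M. Younsi, Holomorphic motions, dimension, area and quasiconformal mappings, J. Math. Pures Appl. 177 (2023), 455--483.

\bibitem{HS} S. Huo and W. Shao, Markov maps and quasi-conformal deformations associated to geometrically finite Kleinian groups, arXiv:2610.19533.

\bibitem{HZ} S. Huo and M. Zinsmeister, On Ruelle's property, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem{KK} T. Kawahira and M. Kisaka, Julia sets appear quasiconformally in the Mandelbrot set, preprint, 2018.

\bibitem{MSS} R. Ma\~n\'e, P. Sad and D. Sullivan, On the dynamics of rational maps, Ann. Sci. \'Ecole Norm. Sup. 16 (1983), 193--217.

\bibitem{MSU} V. Mayer, B. Skorulski and M. Urba\'nski, Regularity and irregularity of fiber dimensions of non-autonomous dynamical systems, Ann. Acad. Sci. Fenn. Math. 38 (2013), 489--514.

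\bibitem{MZ} V. Mayer and A. Zdunik, The failure of Ruelle's property for entire functions, arXiv:1902.03753.

\bibitem{Mc1} C. T. McMullen, Families of rational maps and iterative root-finding algorithms, Ann. of Math. 125 (1987), 467--493.

\bibitem{Mc2} C. T. McMullen, Complex Dynamics and Renormalization, Ann. of Math. Studies 135, Princeton University Press, 1994.

\bibitem{Mc3} C. T. McMullen, Hausdorff dimension and conformal dynamics II: Geometrically finite rational maps, Comment. Math. Helv. 75 (2000), 535--593.

\bibitem{Mc4} C. T. McMullen, The Mandelbrot set is universal, in: The Mandelbrot Set, Theme and Variations, London Math. Soc. Lecture Note Ser. 274, Cambridge University Press, 2000, 1--17.

\bibitem{McS} C. T. McMullen and D. Sullivan, Quasiconformal homeomorphisms and dynamics III: The Teichm\"uller space of a holomorphic dynamical system, Adv. Math. 135 (1998), 351--395.

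\bibitem{PU} F. Przytycki and M. Urba\'nski, Conformal Fractals: Ergodic Theory Methods, London Math. Soc. Lecture Note Ser. 371, Cambridge University Press, 2010.

\bibitem{Ra} T. Ransford, Variation of Hausdorff dimension of Julia sets, Ergodic Theory Dynam. Systems 13 (1993), 167--174.

\bibitem{RY} T. Ransford and M. Younsi, A holomorphic motion with non-subharmonic Hausdorff dimension, arXiv:2610.22644.

\bibitem{RL} J. Rivera-Letelier, On the continuity of Hausdorff dimension of Julia sets and similarity between the Mandelbrot set and Julia sets, Fund. Math. 170 (2001), 287--317.

\bibitem{Ru} D. Ruelle, Repellers for real analytic maps, Ergodic Theory Dynam. Systems 2 (1982), 99--107.

\bibitem{Sh} M. Shishikura, The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets, Ann. of Math. 147 (1998), 225--267.

\bibitem{Ur} M. Urba\'nski, Analytic families of semihyperbolic generalized polynomial-like mappings, Monatsh. Math. 159 (2010), 133--162.

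\end{thebibliography}

\end{document}
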